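\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\Hcb}{H_{\mathrm{cb}}}
\newcommand{\Hb}{H_{\mathrm b}}
\newcommand{\Hc}{H_{\mathrm c}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
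\newcommand{\sA}{\mathsf A}
\newcommand{\sE}{\mathsf E}
\newcommand{\sS}{\mathsf S}
\newcommand{\sh}{\mathsf h}
\newcommand{\sm}{\mathsf m}
\title{The Bounded Characteristic Classes of Anosov Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the bounded Borel class detects the Borel Anosov
representations of free and surface groups in complex simple Lie groups.
It vanishes on them, and it has seminorm at least $v_3$ at a generic point
of the bifurcation locus. Thus every quasi-Hitchin space is a component of
the interior of its vanishing locus. A representation of a free group is
Borel Anosov exactly when the class vanishes on all uniformly small
perturbations over finite covers. The underlying result holds for all
semisimple groups and all degrees $q\ge3$: the vanishing of a continuous
bounded class on $P$-Anosov subgroups is decided by ordinary cohomology if
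and only if the class restricts to zero on the Levi subgroup of $P$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $G$ be a simply connected complex simple Lie group. Let $\Gamma$ be a
nonabelian free group of finite rank, or the fundamental group of a closed
orientable surface of genus at least two, and put
\[
 \cR=\Hom(\Gamma,G).
\]
The \emph{bounded Borel class} $\beta\in\Hcb^3(G;\RR)$ is the pullback of
the class of \cite{BBI} by the adjoint representation, divided by the
Dynkin index of that representation. On a root subgroup $\SL(2,\CC)$ it
restricts to $1$, $2$ or $3$ times the hyperbolic volume class. The norm
of the volume class is the volume $v_3$ of the regular ideal tetrahedron.

Fix a maximal torus and a Borel subgroup $T<B$. The semisimple part of
$g\in G$ is conjugate to some $t\in T$ such that
$\ell_\alpha(g)=\log|\alpha(t)|$ is nonnegative for every simple root
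$\alpha$. We call $g$ \emph{loxodromic} if all these numbers are positive.
Consider the sets
\begin{align*}
 \cA&=\{\rho\in\cR:\rho\text{ is $B$-Anosov}\},\\
 \cB&=\overline{\{\rho\in\cR:\rho(\gamma)\text{ is not loxodromic for some }
       \gamma\ne1\}},\\
 \cZ&=\{\rho\in\cR:\rho^*\beta=0\text{ in }\Hb^3(\Gamma;\RR)\}.
\end{align*}
The points of $\cA$ are the \emph{Borel Anosov} representations, and $\cB$
is the \emph{bifurcation locus}.

If $\Gamma$ is free, fix a basis. The Schreier graph of a finite-index
subgroup $\Gamma'$ has its edges labelled by basis elements. Assign to
each edge with label $x$ an element of $G$ within distance $\varepsilon$
of $\rho(x)$. Multiplication along loops defines a representation
$\rho':\Gamma'\to G$, which we call a \emph{virtual
$\varepsilon$-perturbation} of $\rho$.

\begin{theorem}\label{thm:main}
With this notation, the following statements hold.
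\begin{enumerate}
\item[(i)] One has $\rho^*\beta=0$ for every $\rho\in\cA$.
\item[(ii)] One has $\|\rho^*\beta\|\ge v_3$ on a dense $G_\delta$ subset
of $\cB$.
\item[(iii)] The boundary of $\cA$ lies in $\cB$, and $\cA$ is a union of
connected components of the interior of $\cZ$.
\item[(iv)] If $\Gamma$ is free, then $\rho\in\cA$ if and only if there is
$\varepsilon>0$ such that $\rho'^*\beta=0$ for every virtual
$\varepsilon$-perturbation $\rho'$ of $\rho$.
\end{enumerate}
\end{theorem}

For a surface group, a quasi-Hitchin space is a component of $\cA$ that
contains Hitchin representations. By (iii), it can be defined by the
vanishing of a bounded class. This is a complex counterpart of the
definition of maximal representations by the bounded K\"ahler class
\cite{BIW}. Ordinary cohomology gives no information here, because
$H^3(\Gamma;\RR)=0$.

Assertion (i) is a case of the following theorem, in which the group, the
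parabolic and the degree are general. Every Anosov representation is
Anosov for a parabolic subgroup that is conjugate to its opposite.

\begin{theorem}\label{thm:comparison}
Let $G$ be a connected semisimple real Lie group with finite centre. Let
$P$ be a proper parabolic subgroup conjugate to its opposite, with Levi
subgroup $L$. For $q\ge3$ and $\omega\in\Hcb^q(G;\RR)$, the following are
equivalent.
\begin{enumerate}
\item[(a)] The restriction $\omega|_L$ is zero.
\item[(b)] For every $P$-Anosov representation $\rho$ of a nonelementary
hyperbolic group $\Gamma$, the class $\rho^*\omega\in\Hb^q(\Gamma;\RR)$
vanishes whenever its image in $H^q(\Gamma;\RR)$ does.
\item[(c)] One has $\rho^*\omega=0$ for every $P$-Anosov representation
$\rho$ of a nonabelian free group of finite rank.
\end{enumerate}
\end{theorem}

The bound $q\ge3$ is needed, as the bounded Euler class of a Schottky
subgroup of $\SL(2,\RR)$ shows.

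\subsection{Earlier work}
Soma proved that the bounded volume class of a tame Kleinian group of
infinite covolume vanishes if the group is geometrically finite, and has
seminorm $v_3$ otherwise \cite{Soma}. Farre showed that the seminorm is
also $v_3$ for dense representations in $\mathrm{PSL}(2,\CC)$, and studied
Borel classes of dense representations in higher rank \cite{Farre}.
Theorem~\ref{thm:main} is a higher-rank form of this dichotomy. Density
cannot account for (ii): a point of $\cB$ may be Anosov for a larger
parabolic, and then all nearby representations are discrete and faithful.

For $G=\SL(2,\CC)$, Sullivan's stability theorem \cite{Sullivan} shows
that $\cA$ is the whole interior of $\cZ$. We do not determine whether
this interior has further components in higher rank. This is why finite
covers appear in (iv).

Theorem~\ref{thm:comparison} concerns Monod's question on the comparison
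map $\Hcb^q(G)\to\Hc^q(G)$. Injectivity in degree four was proved by
Bucher--Savini for real-hyperbolic isometry groups \cite{BS} and by
Gu--Cheng--Qi for $\Sp(4,\CC)$ \cite{GCQ}. Kupers--Rudenko--Sierra proved
that the map is always surjective \cite{KRSa}, and that it is not
injective for $\SL(3,\CC)$ in degree five \cite{KRSb}. For a minimal
parabolic, condition (a) is automatic. Hence every class in the kernel
in degree at least three, including theirs, vanishes on all subgroups
that are Anosov for a minimal parabolic; see Corollary~\ref{cor:kernel}.
Related vanishing theorems for cup products were obtained in \cite{AB,BF}.

\subsection{Bounded cohomology and Anosov representations}
We use the following facts from \cite[Chapters~7 and~8]{Monod}.
\begin{enumerate}
\item[(B1)] For a closed subgroup $J<G$, the complex
$L^\infty(G^{\bullet+1})^J$ computes $\Hcb^\bullet(J)$, and the inclusion
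of the $G$-invariants induces restriction.
\item[(B2)] Inflation from the quotient by a closed amenable normal
subgroup is an isometric isomorphism.
\item[(B3)] Restriction to a cocompact lattice is injective and isometric.
\end{enumerate}
Anosov representations were introduced in \cite{Labourie,GW}. They form an
open set and have the following properties.
\begin{enumerate}
\item[(A1)] A $P$-Anosov representation has an equivariant H\"older map
$\zeta:\partial\Gamma\to G/P$ that sends distinct points to opposite flags
\cite{GW,BCLS}.
\item[(A2)] A representation of a hyperbolic group in a complex simple
group is Borel Anosov if and only if there is $\kappa>0$ with
$\ell_\alpha(\rho(\gamma))\ge\kappa|\gamma|_\infty$ for all $\gamma$ and
all simple $\alpha$. Here $|\cdot|_\infty$ is the stable word length
\cite[Corollary~6.6]{KP}.
\item[(A3)] The $P$-Anosov condition is equivalent to an exponential gap
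between the first two singular values in a suitable linear representation
of $G$ \cite{GW,KLP,BPS}. For products along reduced paths in a finite
graph, such a gap is equivalent to the existence of a strictly invariant
family of multicones \cite[Section~5]{BPS}.
\end{enumerate}

\subsection{Outline of the proof}
If $\omega|_L=0$, each boundary point $\xi$ determines a bounded primitive
$b_\xi$ of the pulled-back cocycle. These primitives are permuted by
$\Gamma$, and on simplices near a geodesic their dependence on $\xi$
decays exponentially. Section~\ref{sec:aligned} reduces bounded
cohomology to such simplices and constructs a subdivision homotopy with a
weighted mass bound. In Section~\ref{sec:primitives} the decay is summed
against this homotopy, which turns an ordinary invariant primitive into a
bounded one. The summation is modelled on Sinai's lemma for H\"older
potentials \cite{Sinai}.

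For nonvanishing, we find free subsemigroups of $\Gamma$ whose images are
asymptotic to a Levi subgroup. Section~\ref{sec:levi} shows that such
limits bound the seminorm from below. It uses the convex splitting of
Monod--Zhou \cite{MZ}, applied to a semigroup. Section~\ref{sec:bif}
produces the limits by rescaling a holomorphic family near a
non-loxodromic element. Section~\ref{sec:completion} completes the proofs.

\subsection{Conventions}
All coefficients are real, and $\|\cdot\|$ on cohomology is the Gromov
seminorm. Lie groups carry left-invariant Riemannian metrics. Cochains
are homogeneous in Sections~\ref{sec:aligned} and~\ref{sec:primitives}.
In Section~\ref{sec:levi} we also use the inhomogeneous form
$(g_1,\ldots,g_q)\mapsto c(1,g_1,g_1g_2,\ldots,g_1\cdots g_q)$, whose
differential is defined for any semigroup.

\section{Aligned chains in hyperbolic groups}\label{sec:aligned}

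In this section and the next, $\Gamma$ is a nonelementary hyperbolic group
with a fixed Cayley graph.

Let $C_j$ be the real vector space with basis $\Gamma^{j+1}$. The
\emph{mass} of a chain is its $\ell^1$-norm. Write $x*z$ for the cone
obtained by inserting $x$ as first vertex, so that $\partial(x*z)=z$ for a
cycle $z$ of positive degree. The group acts freely on simplices, so every
choice below can be made equivariantly. The words \emph{bounded} and
\emph{near} refer to constants that may depend on the degree and on the
fixed data, but not on the simplex.

\subsection{Reduction to aligned simplices}
A simplex is \emph{$R$-aligned} if its vertices lie within distance $R$ of
a geodesic segment. Aligned chains in trees are due to Bucher--Monod
\cite{BM}, and the next lemma is a coarse form of their reduction.

\begin{lemma}[Alignment]\label{lem:alignment}
There are constants $R_j$ and an equivariant chain map
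$\sA:C_\bullet\to C_\bullet$ that sends each $j$-simplex to an integral
chain of bounded mass made of $R_j$-aligned simplices. Moreover,
$1-\sA=\partial\sE+\sE\partial$ for an equivariant operator $\sE$ that is
bounded in each degree.
\end{lemma}
\begin{proof}
Let $\sA$ be the identity in degrees zero and one. Let $\sigma$ have
degree $j\ge2$, and suppose that $\sA$ is defined in lower degrees. The
integral cycle $z=\sA\partial\sigma$ has bounded mass, so its vertex set
$X$ has bounded cardinality. Tree approximation \cite[Chapter~2]{GH} gives
a finite metric tree $Y$ with boundedly many vertices, and maps
$r:X\to Y^{(0)}$ and $s:Y^{(0)}\to\Gamma$. The map $s$ preserves distances
up to a bounded additive error, and $sr(x)$ is near $x$.

Among three vertices of a simplex of $z$, one of the three Gromov products
is at most $3R_{j-1}$. Their images in $Y$ therefore span a tripod with a
leg of length at most some constant $R'$. Collapse all edges of $Y$ of
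length at most $R'$, and redefine $s$ by choosing one old vertex above
each new one. There are boundedly many edges, so the stated properties of
$r$ and $s$ persist. Now the images of any three vertices of a simplex of
$z$ lie on a segment. Hence the image of the whole simplex does.

Consider the simplicial complex whose simplices are the sets of vertices
lying on a segment of $Y$. The link of a leaf is a cone whose apex is the
adjacent vertex. Removing leaves one at a time shows that the complex is
contractible. Thus $r_*z=\partial y$ for an integral ordered chain $y$ in
this complex. The pair $(Y,r_*z)$ has finitely many combinatorial types,
so $y$ can be chosen of bounded mass.

If $v$ lies between $v'$ and $v''$ in $Y$, the Gromov product of $s(v')$
and $s(v'')$ at $s(v)$ is bounded. By hyperbolicity, the simplices of
$s_*y$ are therefore aligned with a uniform constant. So are those of the
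prism between $z$ and $s_*r_*z$. Let $\sA\sigma$ be the sum of $s_*y$ and
this prism, so that $\partial\sA\sigma=z$.

Finally, put $\sE=0$ in degree zero and
$\sE\sigma=x_0*(\sigma-\sA\sigma-\sE\partial\sigma)$, where $x_0$ is the
first vertex of $\sigma$. Its mass is bounded by induction.
\end{proof}

\subsection{Subdivision}
Fix $R$, and call the $R$-aligned simplices \emph{aligned}. They span a
subcomplex $C^R_\bullet$. Every geodesic segment in $\Gamma$ lies near a
bi-infinite geodesic. For each aligned $\sigma$, choose such a geodesic,
with endpoints $\xi_\sigma^\pm\in\partial\Gamma$, and a segment $I_\sigma$
of it with the following property: every vertex of $\sigma$ is near
$I_\sigma$, and both endpoints of $I_\sigma$ are near vertices of
$\sigma$. Let $n_\sigma$ be the length of $I_\sigma$. If $\tau$ is a face
of $\sigma$, then $I_\tau$ fellow-travels a subsegment of $I_\sigma$.

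We use Mineyev's bicombing \cite[Theorem~10]{Mineyev}. It assigns
equivariantly to $x,y\in\Gamma$ a chain $\sm[x,y]$ of edges with boundary
$y-x$, supported near a geodesic from $x$ to $y$, such that
\begin{equation}\label{eq:mineyev}
 \|\sm[x,y]\|_1\le C\dist(x,y),\qquad
 \|\sm[x,y]+\sm[y,z]-\sm[x,z]\|_1\le C.
\end{equation}
We regard it as an element of $C_1$ by sending an oriented edge from $u$
to $v$ to $\frac12((u,v)-(v,u))$.

The coefficients of $\sm[x,y]$ are bounded. Indeed, given an edge, choose
$x',y'$ on the geodesic, at bounded distance from each other, such that
neither $\sm[x,x']$ nor $\sm[y',y]$ contains that edge. The choices $x'=x$
and $y'=y$ are allowed. By \eqref{eq:mineyev}, the coefficient is at most
$\|\sm[x',y']\|_1+2C$ in absolute value.

\begin{lemma}[Subdivision]\label{lem:subdivision}
There is an equivariant chain map $\sS:C^R_\bullet\to C_\bullet$ that is
the identity in degree zero and equals $\sm$ in degree one. The chain
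$\sS\sigma$ consists of simplices of bounded diameter near $I_\sigma$. Its
mass is bounded if $\sigma$ has degree at least two.
\end{lemma}
\begin{proof}
For $\sigma$ of degree at least two, the cycle $z=\sS\partial\sigma$ has
bounded mass. This follows from \eqref{eq:mineyev} in degree two and from
the induction hypothesis in higher degrees. Its simplices have bounded
diameter and lie near $I_\sigma$. We must find a filling with the same
three properties. A nearest-point projection and its prism reduce this to
the case where all vertices lie on $I_\sigma$.

On chains with vertices in $I_\sigma$, define a chain map $\mathsf D$ as
follows. It is the identity in degree zero, sends $(x,y)$ to the signed
sum of the positively oriented unit edges between $x$ and $y$, and is zero
in higher degrees. A segment carries no nonzero cellular one-cycle, so
$\mathsf Dz=0$. The cone formula used for $\sE$ gives a homotopy between
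$\mathsf D$ and the identity. Its value on a simplex lies in the convex
hull of that simplex, and has mass bounded in terms of the diameter. Its
value on $z$ is the required filling.
\end{proof}

\subsection{A weighted estimate for the homotopy}
Fix $\varepsilon>0$. For an aligned simplex $\sigma$ and a chain
$z=\sum_\nu a_\nu\nu$, put
\[
 W_\sigma(z)=\sum_\nu|a_\nu|\,
 \max_{x\in\nu}e^{-\varepsilon\dist(x,\partial I_\sigma)},
\]
where $\partial I_\sigma$ consists of the two endpoints of $I_\sigma$.

\begin{lemma}[Weighted mass]\label{lem:weighted}
There is an equivariant operator $\sh:C^R_\bullet\to C_{\bullet+1}$ with
$\partial\sh+\sh\partial=1-\sS$. All vertices of $\sh\sigma$ are near
$I_\sigma$, and
\[
 \|\sh\sigma\|_1\le C(1+n_\sigma),\qquad W_\sigma(\sh\sigma)\le C.
\]
\end{lemma}
\begin{proof}
Put $\sh=0$ in degree zero. Let $o_\sigma$ be a vertex closest to the
midpoint of $I_\sigma$, and define inductively
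\[
 z_\sigma=\sigma-\sS\sigma-\sh\partial\sigma,\qquad
 \sh\sigma=o_\sigma*z_\sigma.
\]
The chain $z_\sigma$ is a cycle, which gives the homotopy identity. The
assertions on vertices and mass follow by induction from
\eqref{eq:mineyev} and Lemma~\ref{lem:subdivision}.

We have $W_\sigma(\sigma)\le1$. In degree one, $\sS\sigma$ has bounded
coefficients and contains boundedly many edges at each distance from
$\partial I_\sigma$. Thus $W_\sigma(\sS\sigma)$ is bounded by a geometric
series. In higher degrees it is bounded by the mass. For a face $\tau$ and
a point $x$ near $I_\tau$, we have
$\dist(x,\partial I_\sigma)\ge\dist(x,\partial I_\tau)-C$. Hence
$W_\sigma(\sh\tau)\le CW_\tau(\sh\tau)$, which is bounded by induction. It
follows that $W_\sigma(z_\sigma)$ is bounded. Finally,
\[
 W_\sigma(o_\sigma*z_\sigma)\le
 W_\sigma(z_\sigma)+Ce^{-\varepsilon n_\sigma/2}\|z_\sigma\|_1,
\]
and the last term is bounded because $\|z_\sigma\|_1\le C(1+n_\sigma)$.
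\end{proof}

\section{Boundary primitives and comparison injectivity}\label{sec:primitives}

Let $G,P,L$ be as in Theorem~\ref{thm:comparison}. The only property of
Anosov representations used in this section is (A1).

\begin{theorem}[Bounded primitives]\label{thm:primitives}
Suppose that $\rho:\Gamma\to G$ has a boundary map as in \textup{(A1)}.
Let $q\ge3$, and let $\omega\in\Hcb^q(G)$ satisfy $\omega|_L=0$. If
$\rho^*\omega$ vanishes in $H^q(\Gamma)$, then it vanishes in
$\Hb^q(\Gamma)$.
\end{theorem}

\subsection{Primitives attached to boundary points}
Represent $\omega$ by a cocycle $c_G$ in $L^\infty(G^{q+1})^G$. The
unipotent radical of $P$ is amenable, so (B2) gives $\omega|_P=0$. By
(B1), $c_G=db$ for some $b\in L^\infty(G^q)^P$.

Convolve every variable on the right with one smooth compactly supported
probability density. This is an equivariant bounded cochain map that
preserves constants, so it induces the identity in cohomology. Its values
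have bounded derivatives along left-invariant vector fields. We may
therefore assume that $c_G$ and $b$ are bounded and Lipschitz, and that
$c_G=db$ everywhere. The same smoothing gives a Lipschitz representative
of any continuous bounded class.

Put $c=\rho^*c_G$. For $\xi\in\partial\Gamma$, choose $g$ with
$\zeta(\xi)=gP$ and define
\[
 b_\xi(x_0,\ldots,x_{q-1})
 =b\bigl(g^{-1}\rho(x_0),\ldots,g^{-1}\rho(x_{q-1})\bigr).
\]
This does not depend on the choice of $g$, and
\begin{equation}\label{eq:bxi}
 db_\xi=c,\qquad b_{\gamma\xi}(\gamma\nu)=b_\xi(\nu),\qquad
 \|b_\xi\|_\infty\le\|b\|_\infty.
\end{equation}
Write $(\xi|\xi')_x$ for the Gromov product at $x$. Since $\zeta$ is
H\"older, we can fix $\varepsilon>0$ such that
$\dist(\zeta(\xi),\zeta(\xi'))\le Ce^{-\varepsilon(\xi|\xi')_1}$.

\begin{lemma}[Exponential decay]\label{lem:decay}
For every $D$ there is $C$ with the following property. If all vertices of
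$\nu\in\Gamma^q$ lie within distance $D$ of a bi-infinite geodesic ending
at $\xi$, then for every $\xi'\in\partial\Gamma$,
\[
 |b_\xi(\nu)-b_{\xi'}(\nu)|\le C\max_{x\in\nu}e^{-\varepsilon(\xi|\xi')_x}.
\]
\end{lemma}
\begin{proof}
Since $b$ is bounded, we may assume that all the Gromov products exceed a
large constant. Then $\xi'$ differs from the other endpoint $\xi^-$ of the
geodesic.

For flags $F,F'$ opposite to $F^-$, let $n(F^-,F,F')$ be the unique element
of the unipotent radical of the stabilizer of $F^-$ that sends $F$ to
$F'$. This function is smooth, is equivariant for conjugation, and equals
$1$ when $F'=F$. Put $n=n(\zeta(\xi^-),\zeta(\xi),\zeta(\xi'))$. For a
vertex $x$ of $\nu$,
\[
 \rho(x)^{-1}n\rho(x)
 =n\bigl(\zeta(x^{-1}\xi^-),\zeta(x^{-1}\xi),\zeta(x^{-1}\xi')\bigr).
\]
The geodesic passes within $D$ of $x$, so the first two arguments lie in a
fixed compact set of opposite pairs. The third is within
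$Ce^{-\varepsilon(\xi|\xi')_x}$ of the second. By left invariance of the
metric,
\[
 \dist\bigl(n^{-1}\rho(x),\rho(x)\bigr)\le Ce^{-\varepsilon(\xi|\xi')_x}.
\]
If $\zeta(\xi)=gP$, then $\zeta(\xi')=ngP$. The assertion now follows from
the Lipschitz bound for $b$.
\end{proof}

\subsection{Correction of an ordinary primitive}
\begin{proof}[Proof of Theorem~\ref{thm:primitives}]
Write $c=df$, where $f$ is $\Gamma$-invariant and possibly unbounded. Take
$R=\max_{j\le q}R_j$, and use the exponent $\varepsilon$ fixed above in
Lemma~\ref{lem:weighted}. For an aligned simplex $\sigma$ put
$b_\sigma=\frac12(b_{\xi_\sigma^+}+b_{\xi_\sigma^-})$. Define invariant
cochains on aligned simplices of degrees $q-2$ and $q-1$ by
\[
 k(\tau)=b_\tau(\sh\tau),\qquad F=f\circ\sS+c\circ\sh+dk.
\]
Since $c\circ\partial=0$, the homotopy identity gives $dF=c$ on $C^R_q$.
We claim that $F$ is bounded.

Let $\sigma$ be aligned of degree $q-1$, with faces $\tau_i$. By
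\eqref{eq:bxi},
\[
 c(\sh\sigma)=b_\sigma(\partial\sh\sigma)
 =b_\sigma(\sigma-\sS\sigma)-b_\sigma(\sh\partial\sigma).
\]
Consequently
\begin{equation}\label{eq:F}
 F(\sigma)=f(\sS\sigma)+b_\sigma(\sigma-\sS\sigma)
 +\sum_i(-1)^i(b_{\tau_i}-b_\sigma)(\sh\tau_i).
\end{equation}
Because $q-1\ge2$, the chain $\sS\sigma$ has bounded mass. Its simplices
have bounded diameter, so they lie in finitely many $\Gamma$-orbits. The
first two terms of \eqref{eq:F} are therefore bounded.

Let $\tau$ be a face of $\sigma$. The geodesics chosen for $\tau$ and
$\sigma$ both fellow-travel $I_\tau$. Label their endpoints so that they
do so in the same direction; this does not change $b_\tau$ or $b_\sigma$.
Let $x$ be near $I_\tau$. The rays from $x$ to $\xi_\tau^+$ and
$\xi_\sigma^+$ both pass near the forward endpoint of $I_\tau$, and the
corresponding statement holds in the backward direction. Thus
\[
 (\xi_\tau^\pm|\xi_\sigma^\pm)_x\ge\dist(x,\partial I_\tau)-C.
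\]
Applying Lemma~\ref{lem:decay} to each simplex of $\sh\tau$ gives
\[
 |(b_\tau-b_\sigma)(\sh\tau)|\le CW_\tau(\sh\tau).
\]
This is bounded by Lemma~\ref{lem:weighted}, which proves the claim.

Lemma~\ref{lem:alignment} now gives $c=d(F\circ\sA+c\circ\sE)$ on all of
$C_q$. The cochain in parentheses is invariant and bounded.
\end{proof}

\section{Levi limits and the seminorm estimate}\label{sec:levi}

A representation whose image is asymptotic to a Levi subgroup along
suitable sequences detects the bounded classes of that subgroup.

Let $G$ be a connected semisimple Lie group with finite centre, and let
$P^\pm=LU^\pm$ be opposite parabolic subgroups. We allow $L=G$. Let
$p:L\to\bar L$ be the quotient by the centre of $L$. The identity
component of $\bar L$ has finite index and is reductive with compact
centre. Hence $\bar L$ contains a cocompact lattice $Q$ \cite{Borel63}.
Fix a nonempty finite symmetric generating set $\Sigma$ of $Q$.

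For $h\in\bar L$ and $g=u^-lu^+$ in the open cell $U^-LU^+$, put
\begin{align*}
 \delta_h(g)={}&\dist(u^-,1)+\dist(u^+,1)+\dist(p(l),h)\\
 &+\|\Ad(l)|_{\mathfrak u^-}\|+\|\Ad(l^{-1})|_{\mathfrak u^+}\|.
\end{align*}
Put $\delta_h=\infty$ outside that cell. A sequence $(g_n)$ has \emph{Levi
limit} $h$ if $\delta_h(g_n)\to0$.

\begin{theorem}[Seminorm estimate]\label{thm:seminorm}
Let $\rho:\Gamma\to G$ be a representation of any group. Suppose that there
are $k_n\in G$ and $\gamma_{h,n}\in\Gamma$ such that
$k_n^{-1}\rho(\gamma_{h,n})k_n$ has Levi limit $h$ for every $h\in\Sigma$.
Then every $\omega\in\Hcb^q(G)$ satisfies
\[
 \|\rho^*\omega\|\ge\|\omega|_L\|.
\]
Moreover, $\rho^*\omega=0$ implies $\omega|_L=0$.
\end{theorem}

\subsection{Products and shadowing}
In the next lemma we suppress the index $n$, and limits are taken as
$n\to\infty$.

\begin{lemma}[Shadowing]\label{lem:shadow}
\textup{(a)} Suppose that $g,g'$ have Levi limits $h,h'$, and that $\eta$
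converges to a point of $U^-m_\infty U^+$ with $m_\infty\in L$. Then
$g\eta g'$ has Levi limit $h\,p(m_\infty)h'$.

\textup{(b)} Suppose that $g_1,\ldots,g_q$ have Levi limits, and let $l_j$
be the $L$-component of $g_j$. If $c$ is a $G$-invariant Lipschitz function
on $G^{q+1}$, then
\[
 c(1,g_1,\ldots,g_1\cdots g_q)-c(1,l_1,\ldots,l_1\cdots l_q)\longrightarrow0.
\]
\end{lemma}
\begin{proof}
Write $g=u^-lu^+$, $g'=w^-l'w^+$ and $u^+\eta w^-=v^-mv^+$. Then $v^\pm$
converge and $m\to m_\infty$. The decomposition of the product is
\begin{equation}\label{eq:gauss}
 g\eta g'=(u^-\,lv^-l^{-1})\,(lml')\,(l'^{-1}v^+l'\,w^+).
\end{equation}
The outer factors tend to $1$ by the contraction conditions, and the
middle factor satisfies those conditions again. This proves (a).

For (b), put $x_i=g_1\cdots g_i=u_i^-y_iu_i^+$, with $x_0=1$. When $\eta=1$,
the elements $v^\pm$ and $m$ in \eqref{eq:gauss} tend to $1$. Each $l_j$ is
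the product of a central element of $L$ and a bounded element. Therefore
$y_i=l_1\cdots l_i\,\epsilon_i$ with $\epsilon_i\to1$.

Apply \eqref{eq:gauss} to $x_q=x_i\cdot(g_{i+1}\cdots g_q)$. It gives
$u_q^-=u_i^-y_iv_iy_i^{-1}$ with $v_i\to1$. This also holds for $i=0$ and
$i=q$, with $v_0=u_q^-$ and $v_q=1$. Hence
\[
 (u_q^-)^{-1}x_i=l_1\cdots l_i\,\epsilon_iv_i^{-1}u_i^+.
\]
After one left translation, the distance between the two tuples thus tends
to zero.
\end{proof}

\subsection{Convex splitting for semigroups}
The following lemma was proved for groups by Monod--Zhou
\cite[Theorems~2.1 and~3.1]{MZ}. We repeat their argument to show that it
uses no inverses in the source.

\begin{lemma}[Deflation]\label{lem:deflation}
Let $\pi:\Lambda\to Q$ be a homomorphism from a semigroup onto a group.
There is a cochain map
$\Theta:\ell^\infty(\Lambda^\bullet)\to\ell^\infty(Q^\bullet)$ of norm one
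with $\Theta\pi^*=1$.
\end{lemma}
\begin{proof}
Multiply means on $\Lambda$ by the rule
$(\mu\nu)(f)=\int\bigl(\int f(xy)\,d\nu(y)\bigr)d\mu(x)$. This product is
associative, affine in each factor, and weak-$*$ continuous in $\mu$. For
$a\in Q$, let $\cM_a$ be the nonempty compact convex set of means that give
full mass to $\pi^{-1}(a)$. Then $\cM_a\cM_{a'}\subset\cM_{aa'}$.

Choose a minimal nonempty closed convex left ideal $I$ of $\cM_1$. For
$y\in I$, the set $\{x\in I:xy=x\}$ is nonempty by the Markov--Kakutani
theorem. It is a closed convex left ideal, so it equals $I$. Fix $e\in I$.
Taking $y=\mu e$ gives $e\mu e=e$ for all $\mu\in\cM_1$.

If $\mu,\mu'\in\cM_a$ and $\nu\in\cM_{a^{-1}}$, then
\[
 e\mu e=e\mu(e\nu e\mu'e)=(e\mu e\nu e)\mu'e=e\mu'e.
\]
Thus $s(a)=e\mu e\in\cM_a$ depends only on $a$, and $s(a)s(a')=s(aa')$.
Define
\[
 (\Theta f)(a_1,\ldots,a_j)=
 \int\cdots\int f(x_1,\ldots,x_j)\,ds(a_j)(x_j)\cdots ds(a_1)(x_1),
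\]
where the last variable is integrated first. Multiplicativity of $s$ shows
that $\Theta$ commutes with the inner faces of the bar differential. It
commutes with the outer faces because means preserve constants. The
remaining assertions are immediate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:seminorm}]
Choose a bounded Lipschitz cocycle $c$ for $\omega$. By (B2),
$c|_L=p^*\bar c+db$, where $\bar c$ is a continuous bounded cocycle on
$\bar L$ and $b$ is bounded.

Let $\Lambda$ be the semigroup of nonempty words in $\Sigma$, with its
surjection $\pi:\Lambda\to Q$. For large $n$, define homomorphisms
$\phi_n:\Lambda\to\Gamma$ and $\lambda_n:\Lambda\to L$ on letters as
follows: $\phi_n(h)=\gamma_{h,n}$, and $\lambda_n(h)$ is the $L$-component
of $k_n^{-1}\rho(\gamma_{h,n})k_n$. Then $p\lambda_n\to\pi$ pointwise.

Conjugation by $k_n$ changes $c$ by the coboundary of a prism cochain of
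norm at most $q\|c\|_\infty$. Let $f$ be any bounded $(q-1)$-cochain on
$\Gamma$. Lemma~\ref{lem:shadow}(b) gives, pointwise on $\Lambda^q$,
\[
 \phi_n^*(\rho^*c+df)=\pi^*\bar c+df_n+o(1),\qquad
 \|f_n\|_\infty\le\|f\|_\infty+\|b\|_\infty+q\|c\|_\infty.
\]
Let $f_\infty$ be a pointwise limit of a subsequence of $(f_n)$. By
Lemma~\ref{lem:deflation},
\[
 \|\bar c|_Q+d\Theta f_\infty\|_\infty
 \le\|\pi^*\bar c+df_\infty\|_\infty\le\|\rho^*c+df\|_\infty.
\]
Take the infimum over $f$ and apply (B2) and (B3) to obtain the
inequality. If $\rho^*\omega=0$, choose $f$ so that the right side is zero.
Then $\bar c|_Q$ has a bounded primitive, and (B3) gives $\omega|_L=0$.
\end{proof}

\section{Rescaling in the bifurcation locus}\label{sec:bif}

We return to the setting of Theorem~\ref{thm:main} and construct Levi
limits near a dense set of points of $\cB$.

For a simple root $\alpha$, let $L_\alpha$ be the Levi subgroup with roots
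$\pm\alpha$, and let $U^+$ be generated by the other positive root groups.
Let $V$ be the fundamental representation whose highest weight $\varpi$ is
dual to $\alpha^\vee$. The weight spaces of $\varpi$ and $\varpi-\alpha$
span an $L_\alpha$-invariant plane $V_0$. Its projectivization identifies
$\bar L_\alpha$ with $\PGL(2,\CC)$. Write $\mathsf t(z)=\diag(z,1)$, so
that $p(t)=\mathsf t(\alpha(t))$ for $t\in T$.

\subsection{Generic neutral elements}
The variety $\cR$ is irreducible; for surface groups this is proved in
\cite{Li}. The group $\Gamma$ is residually free \cite{Baumslag}, and
nontrivial word maps on $G$ are dominant \cite{Borel83}. Therefore
$\rho\mapsto\rho(\gamma)$ is dominant on $\cR$ for every $\gamma\ne1$.

\begin{lemma}[One neutral root]\label{lem:generic}
There is a dense subset of $\cB$ whose points $\rho$ have the following
property after conjugation. There are $\gamma\in\Gamma$, a simple root
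$\alpha$, and a holomorphic disc $u\mapsto\rho_u\in\cR$ with $\rho_0=\rho$,
such that:
\begin{enumerate}
\item $\rho_u(\gamma)\in T$ and $\alpha(\rho_u(\gamma))=\theta e^u$, where
$|\theta|=1$ and $\theta$ is not a root of unity;
\item $|\alpha'(\rho(\gamma))|>1$ for every positive root
$\alpha'\ne\alpha$;
\item $\rho(\Gamma)$ is Zariski dense in $G$, regarded as a real algebraic
group.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to approximate a representation $\rho_*$ for which
$\rho_*(\gamma)$ is not loxodromic, where $\gamma\ne1$. Consider the
variety of pairs $(\rho,t)\in\cR\times T$ such that $t$ is conjugate to the
semisimple part of $\rho(\gamma)$. It is finite over $\cR$. Let $Y$ be a
resolution of an irreducible component that maps onto $\cR$. The map
$Y\to T$ is dominant, so the roots are nonconstant holomorphic functions
on the connected manifold $Y$.

At a point above $\rho_*$, some root $\alpha$ has modulus one. The function
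$\log|\alpha|$ changes sign in every ball around that point. Its zero set
therefore separates the ball, and is not covered there by countably many
submanifolds of real codimension at least two. Each of the following loci
is covered in this way.

The first consists of the points where $d\alpha=0$, or $\alpha$ is a root
of unity, or $\Ad\circ\rho$ is reducible. It is a countable union of
proper subvarieties, because $\Gamma$ maps onto $F_2$ and hence onto a
Zariski dense subgroup. The second is defined by $|\alpha|=|\alpha'|=1$ for
some root $\alpha'\ne\pm\alpha$. The third is defined by
$\tr\Ad\rho(\gamma_i)\in\RR$ for $i=1,2$, where $\gamma_1,\gamma_2$ map to a
basis of $F_2$. In the last two cases the pair of functions gives a
dominant map to $\CC^2$, which is a submersion outside a proper subvariety.

Choose a nearby point with $|\alpha|=1$ outside these loci. Its image
$\rho$ lies in $\cB$, and its image $t$ is regular. After applying a Weyl
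element, we may assume that all positive roots have modulus at least one
at $t$. Only $\pm\alpha$ have modulus one, so one of these two roots is
simple, and we call it $\alpha$. Since $d\alpha\ne0$, there is a disc on
which $\alpha=\theta e^u$. Regularity allows us to conjugate
$\rho_u(\gamma)$ holomorphically into $T$. This proves (1) and (2).

Let $\mathfrak h$ be the Lie algebra of the real Zariski closure of
$\rho(\Gamma)$. It is nonzero because $\rho(\gamma)$ has infinite order. By
irreducibility, $\mathfrak h+i\mathfrak h=\mathfrak g$, and
$\mathfrak h\cap i\mathfrak h$ is $0$ or $\mathfrak g$. In the first case
all adjoint traces are real, which we have excluded. This proves (3).
\end{proof}

\subsection{The rescaled semigroup}
We perturb the parameter by an amount of order $1/N$ and take powers of
order $N$. In the limit, the rotation $\theta$ is replaced by half of the
diagonal torus.

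\begin{proposition}[Rescaling]\label{prop:rescale}
Let $\rho$ and $\alpha$ be as in Lemma~\ref{lem:generic}. There is a
sequence $\rho_N\to\rho$ in $\cB$ such that every element of
$\bar L_\alpha$ is the Levi limit of a sequence $\rho_N(\gamma_N)$ with
$\gamma_N\in\Gamma$.
\end{proposition}
\begin{proof}
By real Zariski density, there is $\eta\in\Gamma$ with
$\rho(\eta)\in U^-mU^+$, where $m\in L_\alpha$ acts on $V_0$ by a matrix
\[
 h_0=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad abcd\ne0,\quad |a|\ne|d|.
\]
Put $z_0=-d/a$, and choose $s_0$ with $e^{2s_0}=z_0$. Then
$\operatorname{Re}s_0\ne0$. Let $N\to\infty$ through integers with
$\theta^N\to1$, and put $w_N=\gamma^N\eta\gamma^N$.

We first choose the parameters. Let $\Pi$ be the $T$-equivariant projection
of $V$ onto $V_0$, and write $g=\rho_{s/N}(\gamma)$. Each weight outside
$V_0$ is obtained from $\varpi$ by subtracting simple roots, at least one
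of which differs from $\alpha$. By (1) and (2), locally uniformly in $s$,
\[
 \varpi(g)^{-N}g^N\longrightarrow\diag(1,e^{-s})\,\Pi.
\]
The group $U^+$ fixes $V_0$ pointwise, and $\Pi u=\Pi$ for $u\in U^-$. Hence
\[
 \varpi(g)^{-2N}\rho_{s/N}(w_N)\longrightarrow
 \diag(1,e^{-s})\,h_0\,\diag(1,e^{-s})\,\Pi.
\]
The limit has exactly two nonzero eigenvalues, counted with multiplicity,
and their sum is $a+de^{-2s}$. For large $N$, the sum of the two
eigenvalues of largest modulus on the left is therefore holomorphic near
$s_0$, and it converges uniformly to this function. By Hurwitz's theorem it
vanishes at points $s_N\to s_0$.

Put $\rho_N=\rho_{s_N/N}$. The two leading eigenvalues of $\rho_N(w_N)$ on
$V$ are opposite. Thus $w_N\ne1$ and $\rho_N(w_N)$ is not loxodromic. We
conclude that $\rho_N\in\cB$, and clearly $\rho_N\to\rho$.

Let $\cS$ be the set of $h\in\bar L_\alpha$ such that
$\inf_{\gamma'\in\Gamma}\delta_h(\rho_N(\gamma'))\to0$. It is closed,
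because $\delta_h\le\delta_{h'}+\dist(h,h')$. It is a semigroup by
Lemma~\ref{lem:shadow}(a). We must show that it is all of $\bar L_\alpha$.

Let $r>0$ and $|\theta'|=1$. Since $\theta$ is an irrational rotation, there
are integers $M_N$ with $M_N/N\to r$ and $\theta^{M_N}\to\theta'$. The
sequence $\rho_N(\gamma^{M_N})$ has Levi limit
$\mathsf t(\theta'e^{rs_0})$. Taking the closure gives
\begin{equation}\label{eq:half}
 \cS\supset\{\mathsf t(z):\log|z|\cdot\log|z_0|\ge0\}.
\end{equation}
In particular $1\in\cS$. Lemma~\ref{lem:shadow}(a), applied with middle
factor $\rho_N(\eta)$, now shows that $h_0\in\cS$.

The matrix $\mathsf t(z_0)h_0$ has trace zero, so its square is trivial in
$\PGL(2,\CC)$. Therefore
\[
 \mathsf t(z_0)^{-1}=h_0\mathsf t(z_0)h_0\in\cS,\qquad
 h_0^{-1}=\mathsf t(z_0)h_0\mathsf t(z_0)\in\cS.
\]
Together with \eqref{eq:half}, this shows that $\cS$ contains the diagonal
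torus and its conjugate by $h_0$. Since $abcd\ne0$, these tori have no
common fixed point on the projective line. Every proper connected complex
subgroup of $\PGL(2,\CC)$ has a fixed point, so the two tori generate the
whole group.
\end{proof}

\section{The vanishing locus and the Anosov condition}\label{sec:completion}

The two main theorems now follow from Theorems~\ref{thm:primitives}
and~\ref{thm:seminorm} and the rescaling construction.

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
Theorem~\ref{thm:primitives} shows that (a) implies (b). Since free groups
have no ordinary cohomology in degree $q$, (b) implies (c).

Assume (c), and use the notation of Section~\ref{sec:levi} with $P^+=P$.
Choose $a$ in the split centre of $L$ such that $(a^n)$ has Levi limit $1$.
For $h\in\Sigma$ choose a lift $l_h\in L$. The flags opposite to a given
flag form a dense open set. We can therefore choose $u_h^\pm\in U^\pm$ so
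that the flags
\[
 P^+,\qquad P^-,\qquad u_h^-\cdot P^+,\qquad (u_h^+)^{-1}\cdot P^-
 \qquad(h\in\Sigma)
\]
are pairwise opposite. Put $g_*=a^M$ and $g_h=u_h^-l_ha^Mu_h^+$.

In the linear representation of (A3), these elements and their inverses
converge projectively to rank-one maps as $M\to\infty$. The images and
kernels of the limits are the lines and hyperplanes attached to the
displayed flags. For large $M$, small balls about these lines thus form a
strictly invariant family of cones. Hence $g_*$ and the $g_h$ define a
$P$-Anosov representation $\rho$ of a free group. By
Lemma~\ref{lem:shadow}(a), the sequence $g_*^ng_hg_*^n$ has Levi limit $h$.
Since $\rho^*\omega=0$, Theorem~\ref{thm:seminorm} gives $\omega|_L=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) The Levi subgroup $T$ of $B$ is amenable, so $\beta|_T=0$. Also
$H^3(\Gamma)=0$. Theorem~\ref{thm:primitives} therefore applies.

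(ii) Fix $\Sigma\subset\PGL(2,\CC)$ as in Section~\ref{sec:levi}, and write
$\delta_h^\alpha$ for the function attached to $L_\alpha$. Let $O_j$ be the
set of $\rho\in\cR$ for which there are a simple root $\alpha$, an element
$k\in G$, and elements $\gamma_h\in\Gamma$ such that
\[
 \delta_h^\alpha\bigl(k^{-1}\rho(\gamma_h)k\bigr)<1/j
 \qquad\text{for all }h\in\Sigma.
\]
This set is open and invariant under conjugation. By
Lemma~\ref{lem:generic} and Proposition~\ref{prop:rescale}, $O_j\cap\cB$ is
dense in $\cB$. Baire's theorem shows that $\cB\cap\bigcap_jO_j$ is a dense
$G_\delta$ subset of $\cB$. For $\rho$ in this subset, one root $\alpha$
occurs for infinitely many $j$. Theorem~\ref{thm:seminorm} and restriction
to the root subgroup $\SL(2,\CC)<L_\alpha$ give
\[
 \|\rho^*\beta\|\ge\|\beta|_{L_\alpha}\|\ge v_3.
\]

(iii) By (i), the open set $\cA$ lies in the interior of $\cZ$. By (ii),
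this interior is disjoint from $\cB$. It remains to show that a component
$\Omega$ of $\cR\setminus\cB$ that meets $\cA$ is contained in $\cA$. This
propagation of the Anosov property in stable families appears in
\cite[Section~6]{MB}; we recall the argument.

For $\gamma\ne1$, the function $\rho\mapsto\ell_\alpha(\rho(\gamma))$ is
positive and harmonic on every holomorphic disc in $\Omega$. Any two points
$\rho,\rho'$ of $\Omega$ are joined by a finite chain of such discs.
Harnack's inequality gives
$\ell_\alpha(\rho'(\gamma))\ge\kappa\,\ell_\alpha(\rho(\gamma))$, with
$\kappa>0$ independent of $\gamma$ and $\alpha$. By (A2), $\rho\in\cA$
implies $\rho'\in\cA$.

(iv) Suppose that $\rho\in\cA$, and take a strictly invariant family of
multicones as in (A3). Strict invariance consists of finitely many open
conditions, each involving a single matrix $\rho(x)^{\pm1}$. For small
$\varepsilon$, the lift of this family to any Schreier graph is therefore
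strictly invariant for every virtual $\varepsilon$-perturbation $\rho'$.
Thus $\rho'$ is Borel Anosov, and $\rho'^*\beta=0$ by (i).

Conversely, suppose that $\rho\notin\cA$, and let $\kappa>0$. By (A2), there
are a simple root $\alpha$ and a cyclically reduced word
$\gamma=x_1\cdots x_n$ with $\ell=\ell_\alpha(\rho(\gamma))<\kappa n$. By
Hall's theorem \cite{Hall}, this word spells an embedded loop at the base
vertex of the Schreier graph of some finite-index subgroup $\Gamma'$. We
spread a perturbation along this loop, following Ma\~n\'e's method for
periodic orbits \cite{Mane}.

Let $K$ be a maximal compact subgroup of $G$. Choose $k_0\in K$ such that
$k_0^{-1}\rho(\gamma)k_0$ lies in $B$ and has $T$-component $t$ with
$\log|\alpha(t)|=\ell$. Put $k_n=k_0$, and for $0<i<n$ choose $k_i\in K$
with $k_iB=\rho(x_{i+1}\cdots x_n)k_0B$. Then $k_{i-1}^{-1}\rho(x_i)k_i\in B$
for all $i$. On the $i$th edge of the loop, replace $\rho(x_i)$ by
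\[
 \rho(x_i)\,k_i\,\alpha^\vee\bigl(e^{-\ell/(2n)}\bigr)\,k_i^{-1}.
\]
The edges are distinct, so this defines a virtual $C\kappa$-perturbation
$\rho_1$, where $C$ depends only on $\rho$. The element
$k_0^{-1}\rho_1(\gamma)k_0\in B$ has $T$-component
$t\,\alpha^\vee(e^{-\ell/2})$, on which $|\alpha|=1$. Hence $\rho_1$ lies in
the bifurcation locus of the free group $\Gamma'$.

By (ii) for $\Gamma'$, there are representations $\rho'$ arbitrarily close
to $\rho_1$ with $\|\rho'^*\beta\|\ge v_3$. They are obtained by arbitrarily
small changes on the edges outside a spanning tree. Since $\kappa$ was
arbitrary, such virtual $\varepsilon$-perturbations exist for every
$\varepsilon>0$.
\end{proof}

\begin{corollary}[The kernel of the comparison map]\label{cor:kernel}
Let $G$ be a connected noncompact semisimple Lie group with finite centre,
let $q\ge3$, and let $\omega\in\Hcb^q(G)$. Let $\rho,\rho'$ be
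representations of a nonelementary hyperbolic group $\Gamma$ that are
Anosov for a minimal parabolic subgroup. If $\rho^*\omega$ and
$\rho'^*\omega$ agree in $H^q(\Gamma)$, then they agree in $\Hb^q(\Gamma)$.
If $\omega$ lies in the kernel of $\Hcb^q(G)\to\Hc^q(G)$, then
$\rho^*\omega=0$.
\end{corollary}
\begin{proof}
The Levi subgroup of a minimal parabolic is amenable, so every class of
positive degree vanishes on it. The second assertion is thus a case of
Theorem~\ref{thm:primitives}. For the first, apply that theorem to
$(\rho,\rho'):\Gamma\to G\times G$, with the product boundary map and the
difference of the two pullbacks of $\omega$.
\end{proof}

In real rank one a cocompact lattice is Anosov. By (B3), the corollary
therefore contains the rank-one injectivity used in \cite{GCQ}, in every
degree $q\ge3$.

\begin{thebibliography}{99}
\bibitem{AB} S.~Amontova and M.~Bucher, \emph{Trivial cup products in
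bounded cohomology of the free group via aligned chains}, Forum Math.
\textbf{34} (2022).
\bibitem{Baumslag} G.~Baumslag, \emph{On generalised free products},
Math. Z. \textbf{78} (1962).
\bibitem{BPS} J.~Bochi, R.~Potrie and A.~Sambarino, \emph{Anosov
representations and dominated splittings}, J. Eur. Math. Soc. \textbf{21}
(2019).
\bibitem{Borel63} A.~Borel, \emph{Compact Clifford--Klein forms of
symmetric spaces}, Topology \textbf{2} (1963).
\bibitem{Borel83} A.~Borel, \emph{On free subgroups of semi-simple groups},
Enseign. Math. \textbf{29} (1983).
\bibitem{BCLS} M.~Bridgeman, R.~Canary, F.~Labourie and A.~Sambarino,
\emph{The pressure metric for Anosov representations}, Geom. Funct. Anal.
\textbf{25} (2015).
\bibitem{BBI} M.~Bucher, M.~Burger and A.~Iozzi, \emph{The bounded Borel
class and $3$-manifold groups}, Duke Math. J. \textbf{167} (2018).
\bibitem{BF} M.~Bucher and R.~Frigerio, \emph{Cup products with volume
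classes in bounded cohomology}, arXiv:2611.32555.
\bibitem{BM} M.~Bucher and N.~Monod, \emph{The bounded cohomology of
$\SL_2$ over local fields and $S$-integers}, arXiv:1609.05013.
\bibitem{BS} M.~Bucher and A.~Savini, \emph{Continuous cochains on
Furstenberg boundaries and injectivity of the comparison map},
arXiv:2510.05333.
\bibitem{BIW} M.~Burger, A.~Iozzi and A.~Wienhard, \emph{Surface group
representations with maximal Toledo invariant}, Ann. of Math. \textbf{172}
(2010).
\bibitem{Farre} J.~Farre, \emph{Borel and volume classes for dense
representations of discrete groups}, arXiv:1811.12761.
\bibitem{GH} \'E.~Ghys and P.~de la Harpe (eds.), \emph{Sur les groupes
hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, 1990.
\bibitem{GCQ} S.~Gu, Y.~Cheng and W.~Qi, \emph{The fourth continuous
bounded cohomology of the complex symplectic group}, arXiv:2609.16848.
\bibitem{GW} O.~Guichard and A.~Wienhard, \emph{Anosov representations:
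domains of discontinuity and applications}, Invent. Math. \textbf{190}
(2012).
\bibitem{Hall} M.~Hall, Jr., \emph{Coset representations in free groups},
Trans. Amer. Math. Soc. \textbf{67} (1949).
\bibitem{KLP} M.~Kapovich, B.~Leeb and J.~Porti, \emph{A Morse lemma for
quasigeodesics in symmetric spaces and Euclidean buildings}, Geom. Topol.
\textbf{22} (2018).
\bibitem{KP} F.~Kassel and R.~Potrie, \emph{Eigenvalue gaps for hyperbolic
groups and semigroups}, J. Mod. Dyn. \textbf{18} (2022), arXiv:2002.07015.
\bibitem{KRSa} A.~Kupers, D.~Rudenko and I.~Sierra, \emph{On the
surjectivity conjectures of Dupont and Monod}, arXiv:2609.03963.
\bibitem{KRSb} A.~Kupers, D.~Rudenko and I.~Sierra, \emph{On the
injectivity conjecture of Monod}, arXiv:2612.22720.
\bibitem{Labourie} F.~Labourie, \emph{Anosov flows, surface groups and
curves in projective space}, Invent. Math. \textbf{165} (2006).
\bibitem{Li} J.~Li, \emph{The space of surface group representations},
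Manuscripta Math. \textbf{78} (1993).
\bibitem{Mane} R.~Ma\~n\'e, \emph{An ergodic closing lemma}, Ann. of Math.
\textbf{116} (1982).
\bibitem{MB} F.~Martin-Baillon, \emph{Lyapunov exponents and stability
properties of higher rank representations}, arXiv:2011.00902.
\bibitem{Mineyev} I.~Mineyev, \emph{Straightening and bounded cohomology of
hyperbolic groups}, Geom. Funct. Anal. \textbf{11} (2001).
\bibitem{Monod} N.~Monod, \emph{Continuous bounded cohomology of locally
compact groups}, Lecture Notes in Math. 1758, Springer, 2001.
\bibitem{MZ} N.~Monod and Z.~Zhou, \emph{Johnson's dimension problem,
bounded cohomology of free groups, and a convex splitting},
arXiv:2612.34396.
\bibitem{Sinai} Ya.~G.~Sinai, \emph{Gibbs measures in ergodic theory},
Russian Math. Surveys \textbf{27} (1972).
\bibitem{Soma} T.~Soma, \emph{Bounded cohomology and topologically tame
Kleinian groups}, Duke Math. J. \textbf{88} (1997).
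\bibitem{Sullivan} D.~Sullivan, \emph{Quasiconformal homeomorphisms and
dynamics II: structural stability implies hyperbolicity for Kleinian
groups}, Acta Math. \textbf{155} (1985).
\end{thebibliography}
\end{document}
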